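\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[T1]{fontenc}

\swapnumbers
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{setup}[theorem]{Setup}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\sO}{\mathcal O}
\newcommand{\sV}{\mathcal V}
\newcommand{\sW}{\mathcal W}
\newcommand{\sH}{\mathcal H}
\newcommand{\sG}{\mathcal G}
\newcommand{\dbar}{\bar\partial}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Log}{Log}
\DeclareMathOperator{\ev}{ev}

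\title{Affine varieties with the homotopy type of a closed manifold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $U$ be a smooth complex affine variety with generically large fundamental group. We show that if $U$ is homotopy equivalent to a closed manifold, then $U$ is a finite \'etale quotient of $(\C^*)^n$. As a consequence, an essential closed manifold has a good complexification in the sense of Totaro if and only if it is flat. The fundamental group is not assumed to be linear or residually finite: we construct holomorphic functions on infinite covers of $U$, and use them to find a non-zero homology class of top degree near the boundary.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Motivation and main result}

Every closed manifold $M$ has small complexifications that are Stein. A large complexification, on the other hand, should impose strong conditions on $M$. If $M$ is K\"ahler, Greb and Wong \cite{GW20} make this precise with the canonical extension $Z_M$, an affine bundle modelled on $\Omega_M$: their conjecture says that $Z_M$ is Stein exactly when $T_M$ is nef (cf.\ \cite{HP24}). The case of surfaces was completed by Denisi and H\"oring \cite{DH26}.

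This conjecture has an older counterpart in real algebraic geometry. A \emph{good complexification} of $M$ is a smooth affine variety $U$ over $\R$ such that $U(\R)$ is diffeomorphic to $M$ and the inclusion $U(\R)\subset U(\C)$ is a homotopy equivalence.

\begin{question}\label{question}\cite{Tot03}
Does a closed manifold have a good complexification if and only if it carries a metric of nonnegative sectional curvature?
\end{question}

The most visible consequence of nonnegative curvature concerns manifolds with a large fundamental group: by the Cheeger--Gromoll theorem \cite{CG71} they have to be flat. For good complexifications, Kulkarni \cite{Kul78} and Totaro \cite{Tot03} found restrictions on the Euler characteristic and the Betti numbers, and Biswas and Mj \cite{BM15} treated dimension three. Biswas, Mj and Parameswaran \cite{BMP15} proved a splitting theorem for the Albanese map, which gives no information when all finite covers have $b_1=0$. McLean \cite{McL12} obtained restrictions under the stronger hypothesis that $U$ is symplectomorphic to $T^*M$.

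In this paper we prove the expected rigidity for large fundamental groups. It turns out to be a statement about complex varieties, in which the real structure plays no role. Following Campana and Koll\'ar \cite{Cam94,Kol93}, we say that the fundamental group of a smooth variety $U$ is \emph{generically large} if there is a point $x_0\in U$ such that for every irreducible curve $C\subset U$ through $x_0$, with normalisation $C^\nu$, the image of $\pi_1(C^\nu)\to\pi_1(U)$ is infinite. One usually asks this of a very general point, but a single point is enough for us.

\begin{theorem}\label{thm:main}
Let $U$ be a smooth complex affine variety of dimension $n$ with generically large fundamental group. Then $U$ is homotopy equivalent to a closed manifold if and only if it has a finite \'etale cover isomorphic to $(\C^*)^n$.
\end{theorem}

The closest result that we are aware of is due to Liu, Maxim and Wang \cite{LMW21}: a smooth variety that is homotopy equivalent to a torus and has a proper Albanese map is semi-abelian. See also \cite{Rog26} for aspherical varieties with nilpotent fundamental group. In Theorem \ref{thm:main} the group is not known in advance, and the main point is to show that it is virtually abelian.

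\begin{example}
The hypotheses of Theorem \ref{thm:main} cannot be relaxed in any of the obvious ways.
\begin{enumerate}
\item The complement of an ample section in a geometrically ruled surface over a curve $C$ is affine and homotopy equivalent to $C$. So it is not enough that $U$ is aspherical.
\item Let $L$ be an ample line bundle on an elliptic curve. The complement of the zero section in the total space of $L$ is quasi-affine, has generically large fundamental group, and retracts onto a Heisenberg nilmanifold. This surface is the obstruction to the Stein property found in \cite{DH26}.
\item A small Grauert tube around a closed hyperbolic manifold is Stein and has the homotopy type of that manifold. So the algebraic structure is essential.
\end{enumerate}
\end{example}

We call a closed connected $n$-manifold $M$ \emph{essential} if there are a torsion-free group $\Pi$ and a map $M\to B\Pi$ that is non-zero on $H_n(\,\cdot\,,\Z/2)$. This holds if $M$ is aspherical, and more generally if $M$ has a map of odd degree to a closed aspherical manifold, for instance if it has an aspherical connected summand. For these manifolds Question \ref{question} has a positive answer:

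\begin{corollary}\label{cor:good}
An essential closed manifold has a good complexification if and only if it carries a flat metric. Each of its good complexifications is then a finite \'etale quotient of $(\C^*)^n$.
\end{corollary}

Our method needs the largeness hypothesis. We do not prove that the fundamental group of an arbitrary good complexification is virtually abelian.

\subsection{Strategy of proof}

By the theorem of Andreotti and Frankel \cite{AF59}, a smooth affine variety of dimension $n$ has the homotopy type of a complex of dimension at most $n$. Our first result says that a large fundamental group forces equality.

\begin{theorem}\label{thm:homology}
Let $U$ be a smooth complex affine variety of dimension $n$ with generically large fundamental group. Then there are a covering $U'\to U$ and a unitary local system of Hilbert spaces $\sW$ on $U'$ such that $H_n(U',\sW)\neq 0$. In particular $U$ is not homotopy equivalent to a complex of dimension less than $n$.
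\end{theorem}

If $U$ is homotopy equivalent to a closed manifold, this covering must be finite and the class must be a multiple of the fundamental class. Our class is supported in a tube around a boundary stratum, and comparing it with its complex conjugate shows that the stratum is a point. Thus the fundamental class is represented by a torus, and Theorem \ref{thm:main} follows.

The starting point for Theorem \ref{thm:homology} is a logarithmic $n$-form with values in a unitary local system (Proposition \ref{prop:start}). For local systems of finite rank, Hodge theory would show that such a form is not exact. In our case the local monodromies can have continuous spectrum accumulating at $1$, so the form need neither have a residue nor be square integrable, and the usual argument does not apply. We therefore move to a boundary stratum by taking a limit of approximate residues. The new form has to be extended back to a covering of $U$, and for this we need a holomorphic function which is small near the stratum and large in the neighbouring directions. The key result is Proposition \ref{prop:key}, which produces such a function whenever the fundamental group of a deeper stratum has infinite index.

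Several ingredients are adapted from earlier work. Sections with high multiplicity on infinite covers were used by Koll\'ar \cite{Kol93,Kol95}, and the comparison of their dimension with the degree of the cover is in the spirit of Napier and Ramachandran \cite{NR98}. Ultralimits of unitary representations are standard, cf.\ \cite{Sha00}; holomorphic forms with Hilbert coefficients are used for compact K\"ahler manifolds in \cite{OAI26}. The choice of the stratum is a version of the tie-breaking argument of Kawamata and Shokurov.

\section{Notation and basic facts}

We work over the complex numbers. Varieties and coverings are connected.

\subsection{The boundary}

\begin{setup}\label{setup}
Let $U$ be a smooth affine variety of dimension $n\geq 1$. By resolving the closure of $U$ in a projective space and blowing up strata, we find a projective manifold $X\supset U$ such that $D=X\setminus U=\sum D_i$ has simple normal crossings, every non-empty intersection $D_I=\bigcap_{i\in I}D_i$ is connected, and there is an ample divisor
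$$
L=\sum a_iD_i,\qquad a_i\in\Z_{>0}.
$$
Let $s_i$ be the canonical section of $\sO_X(D_i)$. For suitable metrics the function $u=-\sum a_i\log|s_i|^2$ is nonnegative and $\omega=i\partial\dbar u$ extends to a K\"ahler form on $X$.

A \emph{face} is a set of indices $I$ with $D_I\neq\emptyset$. This includes $I=\emptyset$, for which $D_I=X$. We set $D_I^\circ=D_I\setminus\bigcup_{k\notin I}D_k$. Choose small regular neighbourhoods $T_I$ of $D_I$ such that $T_K\subset T_I$ if $I\subset K$, and set $T_I^*=T_I\cap U$. Thus $T_I^*$ has the homotopy type of a principal torus bundle over $D_I^\circ$, and the meridians $\gamma_i$ around the divisors $D_i$, $i\in I$, are central in its fundamental group.

Let $H_I$ be the image of $\pi_1(T_I^*)$ in $\pi_1(U)$, and let $U_I\to U$ be the corresponding covering. The manifold $U_I$ is Stein and contains a distinguished copy of $T_I^*$. For $I\subset K$ there is a covering $U_K\to U_I$ that restricts to the inclusion $T_K^*\subset T_I^*$.
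\end{setup}

An \emph{adapted chart} is a polydisc with coordinates $(z,w)$ in which the components of $D$ that meet it are the hyperplanes $\{z_k=0\}$. If the chart is centred on $D_I$, we set
$$
\vol_I=\bigwedge_{k\notin I}\frac{dz_k}{z_k}\wedge dw .
$$
For a form $\theta$ of top degree on $D_I^\circ$, we denote by $\|\theta\|$ the norm of its coefficient with respect to $\vol_I$.

\subsection{Unitary local systems}

A \emph{unitary local system} is the flat bundle associated with a unitary representation on a Hilbert space of arbitrary dimension.

\begin{lemma}\label{lem:local}
Let $\sW$ be a unitary local system on $(\Delta^*)^r\times\Delta^s$, and let $W$ be its space of multivalued flat sections. Let $A_1,\dots,A_r$ be the commuting self-adjoint operators on $W$, with spectral measures carried by $[0,1)$, such that $z^Ae:=\prod z_k^{A_k}e$ is single-valued for all $e\in W$.
\begin{enumerate}
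\item The holomorphic sections of $\sW$ that are locally bounded on $\Delta^{r+s}$ are the sections $z^Af$ with $f\colon\Delta^{r+s}\to W$ holomorphic.
\item Let $\emptyset\neq K\subset\{1,\dots,r\}$ and $0<\delta\leq 1$. Then $\|z^Af\|=O(\max_{k\in K}|z_k|^\delta)$ near the origin if and only if the restriction of $f$ to $\{z_k=0,\ k\in K\}$ takes values in the spectral subspace $\{\sum_{k\in K}A_k\geq\delta\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $\prod|z_k|\cdot\|e\|\leq\|z^Ae\|\leq\|e\|$. Thus if $z^Af$ is bounded, $f$ is meromorphic. For $\varepsilon>0$ its projection to the spectral subspace $\{A_k\leq1-\varepsilon\ \text{for all}\ k\}$ is $O(\prod|z_k|^{\varepsilon-1})$, so it has no poles. These projections converge strongly to the identity, which proves (1).

The condition in (2) is sufficient because $f$ differs from its restriction by $O(\max_{k\in K}|z_k|)$. Conversely let $P$ be the projection to $\{\sum_{k\in K}A_k\leq\delta'\}$ with $\delta'<\delta$. If $|z_k|=\rho$ for $k\in K$ and the other coordinates are fixed and general, then $\|Pf\|=O(\rho^{\delta-\delta'})$. Now let $\rho$ tend to zero.
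\end{proof}

For a unitary local system $\sW$ on $U$, the frames $z^A$ define a holomorphic Hilbert bundle $\overline\sW$ on $X$, the Deligne extension.

We will use the $L^2$ existence theorem of H\"ormander and Demailly \cite{Dem82} for Hilbert bundles. Its proof, by the Bochner--Kodaira--Nakano inequality and Hilbert space duality, does not depend on the rank. We need two special cases.

\begin{fact}\label{fact:hormander}
Let $U'\to U$ be a covering, $\sW$ a unitary local system on $U'$, and $\varphi$ a plurisubharmonic function with $i\partial\dbar\varphi\geq\tau\omega$ for some $\tau>0$. If $\alpha$ is a $\dbar$-closed $\sW$-valued $(n,1)$-form with $\int|\alpha|^2_\omega e^{-\varphi}\omega^n<\infty$, then $\alpha=\dbar\beta$ with $\int|\beta|^2_\omega e^{-\varphi}\omega^n<\infty$.
\end{fact}

\begin{fact}\label{fact:generation}
Let $p\colon U'\to U$ be a covering, and let $\sV$ be the unitary local system on $U$ with fibres $\ell^2(p^{-1}(x))$. There is an integer $m\geq1$ such that the Hilbert space
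$$
\sH=\sH(U'):=H^0(X,\overline\sV(mL))
$$
maps onto every fibre of $\overline\sV(mL)$. Indeed a smooth Hermitian metric on $\overline\sV$ has bounded curvature. So for $m\gg0$, independent of the point $x\in X$, we can solve $\dbar$ with a weight that has a logarithmic pole of coefficient $n$ at $x$.

The elements $h\in\sH$ are holomorphic functions on $U'$ with $|h|^2=O(e^{mu})$.
\end{fact}

\subsection{Monomial valuations}

For a face $I$ we set $\sigma_I=\R_{\geq0}^I$, and we view $\sigma_I$ as a face of the cone $\sigma_K$ if $I\subset K$. For $v\in\sigma_I$ we write $v(\sum b_iD_i)=\sum b_iv_i$.

Let $S\to T_I^*$ be a covering on which the meridians $\gamma_i$, $i\in I$, act with finite order, and let $h$ be a holomorphic function on $S$ with polynomial growth along $D$. On a local branch over a point of $D_I^\circ$ it has a Puiseux expansion $\sum h_\alpha(w)z^\alpha$. For $v\in\sigma_I$ we set
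$$
v_S(h)=\min\{\langle v,\alpha\rangle\ |\ h_\alpha\not\equiv0\},\qquad v_S(0)=+\infty .
$$
By analytic continuation along $D_I^\circ$, this does not depend on the point, the chart or the branch. It is a continuous piecewise linear function of $v$. If $v\in\sigma_{I'}$ with $I'\subset I$, and $S$ is contained in a covering $S'$ of $T_{I'}^*$ on which $h$ is defined with polynomial growth, then $v_{S'}(h)=v_S(h)$. For $S=T_I^*$ we simply write $v(h)$.

\begin{lemma}\label{lem:skoda}
Let $g\neq0$ be a meromorphic function, with poles along $D$, on an adapted chart centred at a point of $D_I^\circ$. For $y\in\sigma_I$ let $Q_y$ be the set of points of the chart where $y_k\leq-\log|z_k|\leq y_k+1$ for all $k\in I$. After shrinking the chart, there are $C,t_0>0$ such that for all $y$ and all $0\leq t\leq t_0$
$$
\sup_{Q_y}|g|\leq Ce^{-y(g)},\qquad \int_{Q_y}|g|^{-2t}\,|\vol_\emptyset|^2\leq Ce^{2t\,y(g)} .
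$$
\end{lemma}

\begin{proof}
The set $F$ of exponents of $g$ that are minimal for the product order is finite, and $g=\sum_{\alpha\in F}z^\alpha h_\alpha$ with $h_\alpha$ holomorphic. Therefore the functions $e^{y(g)}g(e^{-y}z,w)$ are uniformly bounded on a fixed product of annuli and discs. Each of them has a Laurent coefficient equal to $g_\alpha(w)$ for some $\alpha\in F$. So they lie in a compact family of non-zero holomorphic functions, and a small negative power is uniformly integrable on such a family (cf.\ \cite[Section 4.4]{Hor90}).
\end{proof}

\section{Logarithmic forms on the strata}

Throughout this section we work in Setup \ref{setup}.

\begin{definition}\label{def:form}
A \emph{form on a face $I$} consists of
\begin{itemize}
\item a unitary local system $\sW$ on $U_I$ on which the meridians $\gamma_i$, $i\in I$, act trivially, so that it induces a local system on $D_I^\circ$;
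\item a non-zero holomorphic $\sW$-valued form $\theta$ of top degree on $D_I^\circ$ such that $\|\theta\|$ is locally bounded on $D_I$.
\end{itemize}
We say that $\theta$ \emph{decays along} a face $K\supsetneq I$, at the rate $\delta>0$, if
$$
\|\theta\|=O\big(\max_{k\in K\setminus I}|z_k|^\delta\big)
$$
near every point of $D_K$. We denote by $\Sigma(\theta)$ the set consisting of $I$ and the faces $K\supsetneq I$ along which $\theta$ does not decay at any rate.
\end{definition}

Note that if $K\in\Sigma(\theta)$ and $I\subset K'\subset K$, then $K'\in\Sigma(\theta)$.

We will obtain forms as limits. Fix finitely many adapted charts centred on $D_I$, each defined on a neighbourhood of the closed unit polydisc, such that the open unit polydiscs cover $D_I$.

\begin{lemma}\label{lem:limit}
Let $\varepsilon_m\to0$ be nonnegative numbers, and let $\sW_m$ be unitary local systems on $U_I$. Suppose that for every $m$ we are given forms $\theta_{m,a}$ in the charts, not all zero, which satisfy Definition \ref{def:form} up to the following errors:
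\begin{enumerate}
\item the meridians act trivially, and the $\theta_{m,a}$ agree on overlaps, only up to operators at distance at most $\varepsilon_m$ from the identity;
\item only the functions $\|\theta_{m,a}\|\prod_{k\notin I}|z_k|^{\varepsilon_m}$ are bounded.
\end{enumerate}
Then there is a form $\theta$ on $I$ with values in an ultraproduct of the $\sW_m$. If the $\theta_{m,a}$ are bounded and decay along $K$ at a rate $\delta$ independent of $m$, then $\theta$ decays along $K$.
\end{lemma}

\begin{proof}
If the forms are bounded we omit the factor $\prod|z_k|^{\varepsilon_m}$ in what follows. The logarithms of the functions in (2) are plurisubharmonic and bounded above, so they extend across the boundary. Multiply the $m$-th form by a constant so that the maximum of these functions over all the closed unit polydiscs is $1$. By the maximum principle it is attained at a point $x_m$ of the distinguished boundary of one of the polydiscs. These points stay in a compact subset of $D_I^\circ$.

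Fix a non-principal ultrafilter, and let $\sW$ be given by the ultraproduct of the representations of $H_I$. The meridians act trivially on it. By the Cauchy estimates the $\theta_{m,a}$ define holomorphic $\sW$-valued forms of norm at most $1$ on the open unit polydiscs. By (1) these glue to a form $\theta$. It does not vanish at the limit of the $x_m$, by equicontinuity.

For the last statement, the Schwarz lemma for plurisubharmonic functions gives $\|\theta_{m,a}\|\leq\max_{k\in K\setminus I}|z_k|^\delta$ on the unit polydiscs that meet $D_K$. This inequality passes to the limit.
\end{proof}

The next statement is where the hypothesis on the fundamental group enters.

\begin{proposition}\label{prop:start}
If $\pi_1(U)$ is generically large, there is a form on the empty face.
\end{proposition}

\begin{proof}
Let $p\colon Y\to U$ be the universal cover, and let $y_0$ be a point over the point $x_0$ in the definition of generic largeness. We use the notation of Fact \ref{fact:generation}. For $N\geq1$ let $\sH_N\subset\sH$ be the subspace of functions vanishing to order at least $N$ at $y_0$, and let $B\subset Y$ be their common zero set. We claim that $y_0$ is an isolated point of $B$.

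Granting the claim, choose finitely many $h_j\in\sH_N$ with an isolated common zero at $y_0$, and set
$$
\varphi=\frac nN\log\sum|h_j|^2+\frac1Nu .
$$
The weight $e^{-\varphi}$ is not integrable at $y_0$, and it is locally bounded on a punctured neighbourhood. Apply Fact \ref{fact:hormander} to $\dbar(\chi\eta_0)$, where $\eta_0$ is a local holomorphic $n$-form with $\eta_0(y_0)\neq0$ and $\chi$ is a cut-off function. We obtain a non-zero holomorphic $n$-form $\eta_N$ on $Y$ that is square integrable for the weight $e^{-\varphi}$. Since $\varphi\leq\frac{nm+1}Nu+O(1)$, we can view $\eta_N$ as a holomorphic $\sV$-valued form on $U$. The mean value inequality in the coordinates $(\log z,w)$ gives
$$
\|\eta_N\|^2=O\big(e^{(nm+1)u/N}\big).
$$
Now we conclude with Lemma \ref{lem:limit}.

\emph{Proof of the claim.} We show that $B$ is an algebraic variety. The annihilator $E\subset\sH^*$ of $\sH_N$ has finite dimension. Let $\mathbf P(E)$ be its space of lines, and set
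$$
Z=\{(x,[\ell])\in X\times\mathbf P(E)\ |\ \ell\ \text{factors through}\ \ev_x\colon\sH\to\overline\sV(mL)_x\}.
$$
Since $\ev_x$ is surjective, it has locally a holomorphic right inverse $r_x$, and $Z$ is defined by the equation $\ell=\ell\circ r_x\circ\ev_x$. Thus $Z$ is a closed analytic subset. After trivialising $L$ and the tautological bundle, $\lambda=\ell\circ r_x$ is a local nowhere vanishing holomorphic section of $\overline\sV{}^*$ on $Z$.

Let $Z'\subset Z\cap(U\times\mathbf P(E))$ be the set of points where the function $\lambda\in\ell^2(p^{-1}(x))$ is supported at a single point. Sending $y\in B$ to $p(y)$ and the evaluation at $y$ gives a homeomorphism $B\to Z'$; the inverse sends a point to the support of $\lambda$.

The Hilbert tensor product $\sV^*\otimes\sV^*$ has fibres $\ell^2(p^{-1}(x)\times p^{-1}(x))$. Let $P$ be the flat projection onto the functions that vanish on the diagonal. Then $Z'$ is the zero set of $P(\lambda\otimes\lambda)$. This holomorphic section of a unitary local system has polynomial growth along $D$. Written in a frame of the Deligne extension and multiplied by a power of the equation of $D$, it extends holomorphically to the normalisation of $Z$. Hence the closure of $Z'$ is analytic, and $Z'$ is quasi-projective by Chow's theorem.

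If $y_0$ is not isolated in $B$, there is an irreducible algebraic curve in $Z'$ through the corresponding point. Its projection to $U$ has discrete fibres and lifts to $Y$. So it dominates a curve $C\subset U$ through $x_0$, and a subgroup of finite index of $\pi_1(C^\nu)$ has trivial image in $\pi_1(U)$. This contradicts the choice of $x_0$.
\end{proof}

A form that does not decay along a face need not have a residue there. However it always has a residue in the following weak sense.

\begin{lemma}\label{lem:residue}
Let $\theta$ be a form on $I$, and let $K\in\Sigma(\theta)$. Then there is a form $\theta'$ on $K$ such that $\Sigma(\theta')\subset\Sigma(\theta)$.
\end{lemma}

\begin{proof}
We can suppose $K\neq I$. In an adapted chart centred on $D_K$ write $\theta=z^Af\vol_I$ as in Lemma \ref{lem:local}. Let $P_m$ be the spectral projection to $\{\sum_{k\in K\setminus I}A_k\leq1/m\}$. Since the meridians $\gamma_k$, $k\in K$, are central in $H_K$, the image of $P_m$ is a unitary local system on $U_K$. On it these meridians act by operators $1+O(1/m)$. Set
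$$
\theta_m=\prod_{k\notin K}z_k^{A_k}\,(P_mf)|_{D_K}\,\vol_K .
$$
These forms are bounded. As $\theta$ does not decay along $K$, Lemma \ref{lem:local} shows that $\theta_m\neq0$ in some chart. A change of chart multiplies each $z_k$ by a unit $e_k$, so on overlaps the forms $\theta_m$ agree up to the operator $\prod_{k\in K\setminus I}e_k^{A_k}=1+O(1/m)$. Thus Lemma \ref{lem:limit} gives a form $\theta'$ on $K$.

If $\theta$ decays along $K'\supset K$ at the rate $\delta\leq1$, then by Lemma \ref{lem:local} the form $\theta_m$ decays along $K'$ at the rate $\delta-1/m$. Hence $\theta'$ decays along $K'$.
\end{proof}

\section{Holomorphic functions on the coverings}

The form $\theta'$ of Lemma \ref{lem:residue} has values in a new local system, and it is not given as the residue of a global form. In order to extend it we will use a weight of the following type.

\begin{definition}\label{def:barrier}
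Let $\theta$ be a form on a face $J\neq\emptyset$. A \emph{barrier} for $\theta$ is a non-zero holomorphic function $g$ on $U_J$, meromorphic on $T_J$, such that
\begin{enumerate}
\item $v(g)>0$ for some $v\in\sigma_J$;
\item $v(g)<0$ for every $I\in\Sigma(\theta)$ and every non-zero $v\in\sigma_I$ whose support does not contain $J$.
\end{enumerate}
By convention $g=0$ is a barrier for every form on the empty face.
\end{definition}

Our goal in this section is the following statement.

\begin{proposition}\label{prop:key}
In Setup \ref{setup}, suppose that $\pi_1(U)$ is generically large. Then there are a face $J$ and a form $\theta$ on $J$ which has a barrier, such that the covering $U_K\to U_J$ is finite for every $K\in\Sigma(\theta)$.
\end{proposition}

We need to know that a finite number of linear conditions can force functions to be small only on finitely many sheets.

\begin{lemma}\label{lem:finite}
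Let $U'\to U$ be a covering, let $\sH'\subset\sH(U')$ be a subspace of finite codimension $r$, and let $I$ be a face. Consider the components $S$ of the preimage of $T_I^*$ on which the meridians $\gamma_i$, $i\in I$, act with finite order, and for which there is a $v\in\sigma_I$ such that $v_S(h)>0$ for all $h\in\sH'$. Then the sum of their degrees over $T_I^*$ is at most $r$.
\end{lemma}

\begin{proof}
Fix $x\in D_I^\circ$. Near $x$, every local branch of such an $S$ defines a direct summand of $\overline\sV(mL)$ whose rank is the degree of the branch. Suppose that $h(x)$ has a non-zero component in this summand. Then the Puiseux expansion of $h$ on the branch has a non-zero term $z^\alpha$ with $\alpha_i<1-ma_i\leq0$ for all $i\in I$, so $v_S(h)\leq0$ for every $v\in\sigma_I$. Thus $\sH'$ maps to zero in the fibre at $x$ of any finite sum of these summands. But $\sH$ maps onto it by Fact \ref{fact:generation}.
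\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:key}]
By Proposition \ref{prop:start} there are forms with a barrier. Choose one, say $(J,\theta,g)$, such that $|J|$ is maximal. Arguing by contradiction, suppose that $U_K\to U_J$ is infinite for some $K\in\Sigma(\theta)$.

\emph{Step 1. A linear system on $U_K$.}
By continuity there is a $v_1$ in the interior of $\sigma_K$ with $v_1(g)>0$. The restriction of a function $h\in\sH=\sH(U_K)$ to the distinguished copy of $T_K^*$ is a section of $\sO(mL)$ on $T_K$. Set
$$
\sH'=\{h\in\sH\ |\ v_1(h|_{T_K^*})>0\}.
$$
Since all the entries of $v_1$ are positive, the condition $v_1>0$ defines a coherent subsheaf of $\sO(mL)$ whose cokernel is supported on the compact manifold $D_K$. Hence $\sH'$ has finite codimension. It is not zero, since $\sH$ has infinite dimension. We pull back $g$ to $U_K$ and set $\sG=\C g+\sH'$.

\emph{Step 2. Choice of a new face.}
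Consider the triples $(I,S,v)$ where $I\in\Sigma(\theta)$, where $S\subset U_K$ is a component of the preimage of $T_I^*\subset U_J$ on which the $\gamma_i$, $i\in I$, act with finite order, and where $v\in\sigma_I$ satisfies $v(L)=1$. Set
$$
\phi(I,S,v)=\min_{h\in\sG}v_S(h).
$$
For fixed $(I,S)$ the exponents of the elements of $\sG$ are bounded below and have bounded denominators, so $\phi$ is the minimum of finitely many linear functions of $v$. It is positive for $(K,T_K^*)$ and a multiple of $v_1$. By Lemma \ref{lem:finite} it takes a positive value for only finitely many pairs $(I,S)$, and for these $S\to T_I^*$ is finite. Thus $\phi$ has a maximum $c>0$. Choose a triple $(J',S,v_0)$ where it is attained, with $|J'|$ minimal.

Suppose that $\phi(J',S,v)>0$. Then $v(g)>0$, so the support $I'$ of $v$ contains $J$ by Definition \ref{def:barrier}. Therefore $I'\in\Sigma(\theta)$. If $S'$ is the component over $T_{I'}^*$ that contains $S$, we have $\phi(I',S',v)=\phi(J',S,v)$. By minimality of $|J'|$ we obtain
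\begin{equation}\label{eq:strict}
\phi(J',S,v)<c\qquad\text{if}\ \supp v\neq J'.
\end{equation}
Moreover $J'\neq J$. Indeed $\pi_1(T_J^*)$ maps onto $\pi_1(U_J)$, so the preimage of $T_J^*$ in $U_K$ is connected and of infinite degree, while $S$ is finite.

\emph{Step 3. Construction of a barrier.}
There are finitely many pairs $(I,S'')$ such that $J'\subset I\in\Sigma(\theta)$ and $S''\subset S$ is a component over $T_I^*$. If $h\in\sG$ lies outside a finite union of proper subspaces, then $v_{S''}(h)=\phi(I,S'',v)$ for all these pairs and all $v$.

Let $e$ be the degree of $S$. The component of $U_{J'}\times_{U_J}U_K$ that contains $S$ has degree $e$ over $U_{J'}$, because $\pi_1(T_{J'}^*)$ maps onto $\pi_1(U_{J'})$. Let $h'$ be the norm of $h$ for this finite covering. It is a non-zero holomorphic function on $U_{J'}$, meromorphic on $T_{J'}$. For $J'\subset I\in\Sigma(\theta)$ and $v\in\sigma_I$ we have
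$$
v(h')=\sum_{S''}\deg(S'')\,v_{S''}(h)\leq ec\,v(L).
$$
Equality holds for $v=v_0$. By \eqref{eq:strict} the inequality is strict if $v\neq0$ lies on the boundary of $\sigma_{J'}$. Set $\Delta=\sum_{k\notin J'}D_k$, and choose a rational $\tau>0$ such that $ecL+\tau\Delta$ is ample. Then
$$
v(h')<v(ecL+\tau\Delta)
$$
for all $v$ as above with $v(L)=1$ whose support does not contain $J'$. These $v$ form a compact set. So for a rational $c'<ec$ close to $ec$, the same inequality holds for the ample $\mathbb Q$-divisor $L'=c'L+\tau\Delta$, while $v_0(h')>v_0(L')$.

Let $k$ be such that $kL'$ is very ample, and let $q\in H^0(X,\sO_X(kL'))\subset\sO(U)$ be general. Then $v(q)=-k\,v(L')$ for all $v$, so the function $g'=(h')^kq$ satisfies
$$
v(g')=k\,\big(v(h')-v(L')\big).
$$
By Lemma \ref{lem:residue} there is a form $\theta'$ on $J'$ with $\Sigma(\theta')\subset\Sigma(\theta)$. The inequalities above say that $g'$ is a barrier for $\theta'$. This contradicts the maximality of $|J|$.
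\end{proof}

\section{A cycle near the boundary}

We first show that in the situation of Proposition \ref{prop:key} one can take residues in the ordinary sense. Let $(\sW,\theta)$ be a form on $J$, and let $K\supset J$ be a face. The vectors fixed by the meridians $\gamma_k$, $k\in K$, form an orthogonal direct summand $\sW^K$ of $\sW|_{T_K^*}$, which induces a local system on $D_K^\circ$. The projection of $\theta$ to $\sW^K$ has logarithmic poles along the $D_k$, $k\in K\setminus J$. We denote its Poincar\'e residue on $D_K^\circ$ by $\theta_K$.

\begin{lemma}\label{lem:gap}
In Proposition \ref{prop:key} we can choose $\theta$ such that for some face $K\supset J$ the residue $\theta_K$ is non-zero and decays along every face $K'\supsetneq K$.
\end{lemma}

\begin{proof}
Let $N\subset H_J$ be the intersection of the conjugates of the groups $H_I$, $I\in\Sigma(\theta)$. It is a normal subgroup of finite index. Let $Z$ be its centre. If $J\cup\{k\}\in\Sigma(\theta)$, the meridian $\gamma_k$ commutes with $N$, so it has a power in $Z$.

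The group $H_J$ acts on the compact dual group $\hat Z$ through a finite quotient. Choose a character in the support of the spectral measure of a non-zero value of $\theta$, and a basis of invariant open neighbourhoods of its orbit. The corresponding spectral projections $P_m$ commute with $H_J$, and $P_m\theta\neq0$. Apply Lemma \ref{lem:limit} to the forms $P_m\theta$, and replace $\theta$ by the limit. The set $\Sigma(\theta)$ does not grow, so the conclusion of Proposition \ref{prop:key} still holds. In addition every element of $Z$ now has finite spectrum.

Let $k\notin J$ be such that $J\cup\{k\}$ is a face. Either $\gamma_k$ has finite spectrum, or $\theta$ decays along $J\cup\{k\}$. Write $\theta=z^Af\vol_J$. In both cases there is a $\delta>0$ such that $f|_{z_k=0}$ has no component in the spectral subspace $\{0<A_k<\delta\}$.

Now let $K\supset J$ be a maximal face with $\theta_K\neq0$, and let $k\notin K$ be such that $K\cup\{k\}$ is a face. Since $\theta_{K\cup\{k\}}=0$, the projection of $f|_{D_{K\cup\{k\}}}$ to $\sW^K$ lies in $\{A_k\geq\delta\}$. By Lemma \ref{lem:local} the form $\theta_K$ decays along $K\cup\{k\}$, and hence along every larger face.
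\end{proof}

\begin{setup}\label{setup:cycle}
Suppose that $\pi_1(U)$ is generically large. Let $J\subset K$, $\sW$ and $\theta$ be as in Lemma \ref{lem:gap}, let $g$ be a barrier for $\theta$, and set $d=\dim D_K$. Fix $v$ in the interior of $\sigma_K$ with $v(g)>0$.

Let $\xi$ be a closed smooth $d$-form with compact support on $D_K^\circ$ and values in $(\sW^K)^*$. Let $r$ be a smooth retraction onto $D_K^\circ$, defined near the support of $\xi$. Set $y_k=-\log|s_k|$, and fix a real test function $\chi$ on $(-1,1)$ with integral $1$. For $s\gg0$ the formula
$$
\Xi_s(\xi)=\bigwedge_{k\in K}\chi(y_k-sv_k)\,dy_k\wedge r^*\xi
$$
defines a closed $\sW^*$-valued $n$-form with compact support in $T_K^*\subset U_J$. Its class
$$
\Xi(\xi)\in H^n_c(U_J,\sW^*)\simeq H_n(U_J,\sW^*)
$$
does not depend on $s$. It is the tube over the cycle dual to $\xi$.
\end{setup}

\begin{proposition}\label{prop:extension}
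In Setup \ref{setup:cycle} there is a holomorphic $\sW$-valued $n$-form $\eta$ on $U_J$ such that for every $\xi$
\begin{equation}\label{eq:period}
\int_{U_J}\eta\wedge\Xi(\xi)=\pm(2\pi i)^{|K|}\int_{D_K^\circ}\theta_K\wedge\xi .
\end{equation}
\end{proposition}

\begin{proof}
If $J=\emptyset$ we take $\eta=\theta$, and \eqref{eq:period} is the residue formula. Suppose that $J\neq\emptyset$.

\emph{Step 1. A smooth extension.}
Cover $D_J$ by finitely many adapted charts contained in $T_J$. In each of them let $\Theta_a$ be the product of $\bigwedge_{j\in J}dz_j/z_j$ with the pull-back of $\theta$ by the coordinate projection. Let $\rho_a$ be test functions in the charts whose sum is $1$ near $D_J$. We view $\Theta=\sum\rho_a\Theta_a$ as a smooth $(n,0)$-form on $U_J$, and set $\alpha=\dbar\Theta$.

The forms $\Theta_a$ have bounded coefficients with respect to $\vol_\emptyset$, and they inherit the decay of $\theta$. They have the same residue on $D_J$, so $\|\Theta_a-\Theta_b\|=O(\max_{j\in J}|z_j|)$ by the Schwarz lemma. Let $x\in D_I^\circ$ be a point in the support of some $\rho_a$; then $I\cup J$ is a face. Near $x$ the coefficient of $\alpha$ with respect to $\vol_\emptyset$ is a $(0,1)$-form whose $\omega$-norm is
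\begin{itemize}
\item bounded;
\item $O(\max_{j\in J}|z_j|)$ if $J\subset I$;
\item $O(\max_{k\in I'\setminus J}|z_k|^\delta)$ for some $\delta>0$ if $I'\subset I$ and $I'\cup J\notin\Sigma(\theta)$.
\end{itemize}
Thus on the set $Q_y$ of Lemma \ref{lem:skoda} this norm is $O(e^{-b(y)})$, where $b\geq0$ is a continuous function on $\sigma_I$, homogeneous of degree one, with the following property: if $b(y)=0$, then $\supp y$ does not contain $J$ and $J\cup\supp y\in\Sigma(\theta)$.

\emph{Step 2. Correction.}
Since $g$ is a barrier, we have $y(g)<0$ for every $y\neq0$ with $b(y)=0$. By compactness, for $t>0$ small there is an $\varepsilon>0$ such that
$$
t\,y(g)-b(y)\leq-\varepsilon|y|\qquad\text{for all}\ y\in\sigma_I .
$$
Summing the estimate of Lemma \ref{lem:skoda} over the integral points $y$, and over a finite cover of the supports of the $\rho_a$, we get $\int|\alpha|^2_\omega|g|^{-2t}\omega^n<\infty$. Set
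$$
\varphi=t\log|g|^2+\tau u,\qquad\tau>0 .
$$
As $u\geq0$, Fact \ref{fact:hormander} gives a form $\beta$ with $\dbar\beta=\alpha$ and $\int|\beta|^2_\omega e^{-\varphi}\omega^n<\infty$. The form $\eta=\Theta-\beta$ is holomorphic of top degree, hence closed.

\emph{Step 3. The periods.}
On the support of $\Xi_s(\xi)$ we have $\log|g|\leq-s\,v(g)+O(1)$ and $u=2s\,v(L)+O(1)$. We choose $\tau$ such that $\tau\,v(L)<t\,v(g)$. Then $\varphi$ is bounded above on the union of these supports, so the $L^2$-norm of $\beta$ on the support of $\Xi_s(\xi)$ tends to zero. In the coordinates $(\log z,w)$ the forms $\Xi_s(\xi)$ are uniformly bounded and their supports have bounded volume. Hence $\int\beta\wedge\Xi_s(\xi)\to0$.

On the other hand only the projection of $\Theta$ to $\sW^K$ contributes to $\int\Theta\wedge\Xi_s(\xi)$. On the support of $\Xi_s(\xi)$ this projection is $\pm\bigwedge_{k\in K}dz_k/z_k\wedge\theta_K+o(1)$. So the integral converges to the right hand side of \eqref{eq:period}. Since $\int\eta\wedge\Xi_s(\xi)$ does not depend on $s$, the statement follows.
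\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:homology}]
We use Setup \ref{setup:cycle}. Let $\mathcal A^\bullet$ be the complex of sheaves on $D_K$ whose sections are the smooth $(\sW^K)^*$-valued forms on $D_K^\circ$ with the following local property: their coefficients in the coordinates $(\log z,w)$, and all the derivatives of these coefficients, are $O(\prod_{k\notin K}|z_k|^\varepsilon)$ for some $\varepsilon>0$. These sheaves are fine. At a boundary point the complex is exact, as one sees by integrating along the rays $|z_k|\to0$ for one index $k$. Thus its global sections compute the cohomology of $D_K^\circ$ with compact supports.

The conjugate form $\bar\theta_K$ is closed and has values in $(\sW^K)^*$. By Lemma \ref{lem:gap} and the Cauchy estimates it is a section of $\mathcal A^d$. So we can write
\begin{equation}\label{eq:xi}
\xi=\bar\theta_K-d\zeta ,
\end{equation}
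where $\xi$ has compact support and $\zeta$ is a section of $\mathcal A^{d-1}$. By Stokes' formula
$$
\int\theta_K\wedge\xi=\int\theta_K\wedge\bar\theta_K\neq0 .
$$
By Proposition \ref{prop:extension} the class $\Xi(\xi)\in H_n(U_J,\sW^*)$ is not zero.
\end{proof}

\section{Proof of the main result}

We first settle the case where the fundamental group is already known to be abelian.

\begin{lemma}\label{lem:torus}
Let $U$ be a smooth affine variety of dimension $n$ with generically large fundamental group. Suppose that $U$ is homotopy equivalent to a closed oriented $n$-manifold and that $\pi_1(U)\simeq\Z^r$ with $r\leq n$. Then $U$ has a finite \'etale cover isomorphic to $(\C^*)^n$.
\end{lemma}

\begin{proof}
The quasi-Albanese map $a\colon U\to G$ induces an isomorphism on fundamental groups. It contracts no curve through $x_0$, so $\dim G\geq n$. If the semi-abelian variety $G$ has abelian part of dimension $q$, then $r=\dim G+q$. Hence $G=(\C^*)^n$ and $a$ is dominant.

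Choose a non-zero Laurent polynomial $P$ such that $a$ is a finite covering over $\{P\neq0\}$. Let $\Log\colon G\to\R^n$ be the map $z\mapsto(\log|z_i|)$. The complement of the amoeba $\Log\{P=0\}$ has finitely many components $\Omega_j$. They are convex, and they contain translates of the normal cones at all the vertices of the Newton polytope \cite[Chapter 6, Section 1]{GKZ94}. In particular the convex hull of their union is $\R^n$. After a base change by an isogeny $z\mapsto z^N$, which replaces $U$ by a finite \'etale cover, we can suppose that the covering is trivial over every $\Log^{-1}(\Omega_j)$.

Every sheet of these trivial coverings contains a compact torus on which the form $a^*(\bigwedge dz_i/z_i)$ has integral $(2\pi i)^n$. Since $H_n(U,\C)\simeq\C$, all these tori are homologous. Let $f\in\sO(U)$. Its Laurent coefficients on a sheet are the integrals over this torus of holomorphic $n$-forms defined on $U$. So $f$ has the same Laurent series on all the sheets. The domain of convergence of a Laurent series is logarithmically convex, so this series converges on $G$, and $f=a^*F$ for a holomorphic function $F$. As $F$ is a multiple of the trace of $f$, it is rational and therefore regular. Thus $a^*\colon\sO(G)\to\sO(U)$ is an isomorphism.
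\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Suppose first that $U$ is finitely covered by $(\C^*)^n$. A finite \'etale cover of a torus is a torus, so we can suppose the covering to be Galois. The Galois group acts by affine maps on the target of $\Log$, and has a fixed point there. Hence $U$ retracts onto a free quotient of a compact torus.

Suppose now that $U$ is homotopy equivalent to a closed manifold $M$. The hypotheses are stable under finite \'etale covers, so we can suppose that $M$ is oriented. We have $\dim M\leq n$ by \cite{AF59}. Let $M_J\to M$ be the covering that corresponds to $U_J$, and let
$$
0\neq\Xi(\xi)\in H_n(U_J,\sW^*)\simeq H_n(M_J,\sW^*)
$$
be the class constructed in the proof of Theorem \ref{thm:homology}. Its existence shows that $\dim M=n$ and that $M_J$ is compact. Thus $H_n(M_J,\sW^*)$ is the space of flat sections of $\sW^*$, and $\Xi(\xi)$ is a multiple of $[M_J]\otimes e$ for a flat section $e$ of norm one.

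In particular the class does not change if we project orthogonally to the line $\C e$. Denote by $\xi^e$ and $\zeta^e$ the scalar forms obtained by this projection, and set $\theta^e=e(\theta_K)$. Then $\Xi(\xi^e)$ generates $H_n(U_J,\C)\simeq\C$, and the closed form $e(\eta)$ has a non-zero integral on it. The conjugate class $\Xi(\overline{\xi^e})$ is also a generator, so by \eqref{eq:period}, \eqref{eq:xi} and Stokes' formula
$$
0\neq\int_{D_K^\circ}\theta^e\wedge\overline{\xi^e}=\int_{D_K^\circ}\theta^e\wedge(\theta^e-d\overline{\zeta^e})=\int_{D_K^\circ}\theta^e\wedge\theta^e .
$$
The form $\theta^e$ has type $(d,0)$, so this is possible only if $d=0$.

Therefore $D_K$ is a point, and $\Xi(\xi^e)$ is a multiple of the class of a small torus $(S^1)^n$ around it. We obtain a map $(S^1)^n\to M_J$ of non-zero degree, so the image of $\Z^n$ has finite index in $\pi_1(U)$. Lemma \ref{lem:torus} now applies to a finite \'etale cover of $U$.
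\end{proof}

For the corollary we have to pass from the topological to the algebraic notion of largeness. This is the only step in which the real structure is used to obtain a restriction.

\begin{lemma}\label{lem:essential}
Let $U$ be a smooth affine variety over $\R$ such that $M=U(\R)$ is a closed connected manifold and $\pi_1(M)\to\pi_1(U(\C))$ is an isomorphism. If $M$ is essential, then $\pi_1(U(\C))$ is generically large.
\end{lemma}

\begin{proof}
Let $\rho\colon\pi_1(U(\C))\to\Pi$ be the homomorphism given by the essentiality of $M$. Let $U_\C\dashrightarrow S$ be the Shafarevich map, which exists for every normal variety \cite[Theorem 4.1]{Kol93}. It has connected general fibres, and a subvariety through a very general point is contracted if and only if the fundamental group of its normalisation has finite image. We have to show that $k=\dim S$ is equal to $n$. The subfield $\C(S)\subset\C(U)$ is canonical, so it is stable under complex conjugation and the map is defined over $\R$.

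By flattening we can choose a smooth real projective model $S$ such that the closure of the graph in $U\times S$ is flat over $S$. Let $\hat U$ be its normalisation. Then $\hat U\to U$ is proper and birational, and $f\colon\hat U\to S$ is open. After blowing up $S$ further, we can suppose that $f$ is a topological fibre bundle outside a simple normal crossings divisor $\Delta$ \cite{Ver76}.

We claim that $\rho$ is trivial on $\pi_1(f^{-1}(B))$ if $B\subset f(\hat U)$ is a polydisc adapted to $\Delta$. By normality this group is a quotient of $\pi_1(f^{-1}(B\setminus\Delta))$. Since $\Pi$ is torsion-free, $\rho$ is trivial on the general fibre and induces a homomorphism $\pi_1(B\setminus\Delta)\to\Pi$. Take a point of $\hat U$ over a general point of a branch of $\Delta$, and a small holomorphic disc through it that is not contained in $f^{-1}(\Delta)$. The boundary of this disc is contractible in $\hat U$ and maps to a positive power of the meridian of the branch. So the image of every meridian is a torsion element, hence trivial. This proves the claim.

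Let $M'$ be the real locus of a real resolution of $\hat U$. It is a closed $n$-manifold, and $M'\to M$ has degree one modulo $2$. The image of $M'$ is a compact subset of the $k$-manifold $S(\R)$. It can be covered by $k+1$ open subsets of $S(\R)$ whose components are each contained in one of the polydiscs $B$. Thus $M'$ is covered by $k+1$ open sets on which the principal $\Pi$-bundle is trivial. By Milnor's join construction the map $M'\to B\Pi$ factors, up to homotopy, through a complex of dimension $k$. Since it is non-zero on $H_n(\,\cdot\,,\Z/2)$, we get $k=n$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:good}]
A flat manifold is the quotient of $(S^1)^n$ by a finite group acting freely by affine maps. The action extends to $(\C^*)^n$, and the quotient is a good complexification.

Conversely let $U$ be a good complexification of an essential manifold $M$. By Lemma \ref{lem:essential} and Theorem \ref{thm:main} there is a finite Galois covering $(\C^*)^n\to U_\C$. The preimage $M'$ of $M$ is connected, and the complex conjugation lifts to a real structure on $(\C^*)^n$ that fixes $M'$ pointwise. It acts trivially on the fundamental group, so it is of the form $z_i\mapsto c_i/\bar z_i$. Its fixed locus is therefore a compact torus of dimension $n$, which must be equal to $M'$. The deck transformations are monomial maps composed with translations, so they act on $M'$ by affine maps. A finite group of affine maps preserves a flat metric, and this metric descends to $M$.
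\end{proof}

\begin{thebibliography}{BMP15}

\bibitem[AF59]{AF59} A. Andreotti and T. Frankel, \emph{The Lefschetz theorem on hyperplane sections}, Ann. of Math. \textbf{69} (1959), 713--717.

\bibitem[BM15]{BM15} I. Biswas and M. Mj, \emph{Quasiprojective three-manifold groups and complexification of three-manifolds}, Int. Math. Res. Not. (2015), arXiv:1402.6418.

\bibitem[BMP15]{BMP15} I. Biswas, M. Mj and A. J. Parameswaran, \emph{A splitting theorem for good complexifications}, arXiv:1503.08006.

\bibitem[Cam94]{Cam94} F. Campana, \emph{Remarques sur le rev\^etement universel des vari\'et\'es k\"ahl\'eriennes compactes}, Bull. Soc. Math. France \textbf{122} (1994), 255--284.

\bibitem[CG71]{CG71} J. Cheeger and D. Gromoll, \emph{The splitting theorem for manifolds of nonnegative Ricci curvature}, J. Differential Geom. \textbf{6} (1971), 119--128.

\bibitem[Dem82]{Dem82} J.-P. Demailly, \emph{Estimations $L^2$ pour l'op\'erateur $\bar\partial$ d'un fibr\'e vectoriel holomorphe semi-positif au-dessus d'une vari\'et\'e k\"ahl\'erienne compl\`ete}, Ann. Sci. \'Ecole Norm. Sup. \textbf{15} (1982), 457--511.

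\bibitem[DH26]{DH26} F. A. Denisi and A. H\"oring, \emph{Canonical extensions of ruled surfaces over elliptic curves}, arXiv:2610.03048.

\bibitem[GKZ94]{GKZ94} I. M. Gelfand, M. M. Kapranov and A. V. Zelevinsky, \emph{Discriminants, resultants, and multidimensional determinants}, Birkh\"auser, 1994.

\bibitem[GW20]{GW20} D. Greb and M. L. Wong, \emph{Canonical complex extensions of K\"ahler manifolds}, J. Lond. Math. Soc. \textbf{101} (2020), 786--827.

\bibitem[HP24]{HP24} A. H\"oring and T. Peternell, \emph{Stein complements in compact K\"ahler manifolds}, arXiv:2111.03303.

\bibitem[H\"or90]{Hor90} L. H\"ormander, \emph{An introduction to complex analysis in several variables}, third edition, North-Holland, 1990.

\bibitem[Kol93]{Kol93} J. Koll\'ar, \emph{Shafarevich maps and plurigenera of algebraic varieties}, Invent. Math. \textbf{113} (1993), 177--215.

\bibitem[Kol95]{Kol95} J. Koll\'ar, \emph{Shafarevich maps and automorphic forms}, Princeton University Press, 1995.

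\bibitem[Kul78]{Kul78} R. S. Kulkarni, \emph{On complexifications of differentiable manifolds}, Invent. Math. \textbf{44} (1978).

\bibitem[LMW21]{LMW21} Y. Liu, L. Maxim and B. Wang, \emph{Perverse sheaves on semi-abelian varieties}, Selecta Math. \textbf{27} (2021).

\bibitem[McL12]{McL12} M. McLean, \emph{The growth rate of symplectic homology and affine varieties}, Geom. Funct. Anal. \textbf{22} (2012), 369--442.

\bibitem[NR98]{NR98} T. Napier and M. Ramachandran, \emph{The $L^2$ $\bar\partial$-method, weak Lefschetz theorems, and the topology of K\"ahler manifolds}, J. Amer. Math. Soc. \textbf{11} (1998), 375--396.

\bibitem[OAI26]{OAI26} OpenAI, \emph{The abelianity conjecture for special compact K\"ahler manifolds}, preprint, 2026, github.com/openai/math.

\bibitem[Rog26]{Rog26} V. Rogov, \emph{Topology of higher Albanese maps and aspherical varieties with nilpotent fundamental group}, arXiv:2607.19013.

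\bibitem[Sha00]{Sha00} Y. Shalom, \emph{Rigidity of commensurators and irreducible lattices}, Invent. Math. \textbf{141} (2000), 1--54.

\bibitem[Tot03]{Tot03} B. Totaro, \emph{Complexifications of nonnegatively curved manifolds}, J. Eur. Math. Soc. \textbf{5} (2003), 69--94.

\bibitem[Ver76]{Ver76} J.-L. Verdier, \emph{Stratifications de Whitney et th\'eor\`eme de Bertini--Sard}, Invent. Math. \textbf{36} (1976), 295--312.

\end{thebibliography}

\end{document}
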